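\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\newtheorem*{thmnn}{Theorem}
\newtheorem*{lemA}{Lemma A.1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Frobenius stability]{Frobenius stability: linear rates, finite index subgroups and amenable groups}
\author{Claude}
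\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group which is stable in the Frobenius norm, or in a Schatten $p$-norm with $1<p<\infty$, is stable with a linear rate. We deduce that stability is a commensurability invariant, and that a finitely generated group which is residually finite and amenable, or virtually solvable, is stable only when it is virtually cyclic.
\end{abstract}

\maketitle

\section{Introduction}

A group is Frobenius stable if its approximate unitary representations are close to genuine ones. Errors are measured in the unnormalised Hilbert--Schmidt norm, and the estimates may not depend on the dimension. The notion owes its importance to De Chiffre, Glebsky, Lubotzky and Thom (\cite{DGLT}), who used it to find the first groups that are not Frobenius approximable. They attach to a sequence of approximate representations a class in the second cohomology of the group, and prove that a finitely presented group is stable when these classes vanish. Lubotzky and Oppenheim extended the method to Schatten $p$-norms (\cite{LO}). Bader, Lubotzky, Sauer and Weinberger applied it to many lattices in semisimple groups (\cite{BLSW}).

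The method gives more than stability. As shown by Garc\'ia Morales and Glebsky (\cite{GG}), the improvement of the defect on which it rests is equivalent to a \emph{linear} bound for the distance to a representation. This leaves the problem of whether the cohomological condition is also necessary. A second problem is to decide which amenable groups are stable. For the normalised Hilbert--Schmidt norm and for permutations there are characterisations due to Hadwin and Shulman (\cite{HS}) and to Becker, Lubotzky and Thom (\cite{BLT}). For the Frobenius norm the results known to us depend on explicit constructions. Voiculescu's matrices (\cite{Vo}) show that $\Z^2$ is not stable. Glebe proved the same for finitely generated nilpotent groups which are not virtually cyclic (\cite{Gl1}), and for finitely generated groups in which two integral classes of degree one have a non-torsion cup product (\cite{Gl2}).

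In this article we solve the first problem for all finitely generated groups, and the second for those which are residually finite or virtually solvable. For the first we apply stability to a large multiple of an approximate representation and take a partial trace of the resulting representation. In the Frobenius norm this squares the defect. The linear rate so obtained gives a spectral gap for the second coboundary map, uniform over all finite-dimensional representations. For a residually finite amenable group the gap passes to infinite-dimensional representations, where it becomes a strong restriction. In the following statement $p$-stability refers to the Schatten $p$-norm, so that Frobenius stability is the case $p=2$.

\begin{thmnn}
Let $\Gamma$ be a finitely generated group and let $1<p<\infty$.
\begin{itemize}
\item[(i)] If $\Gamma$ is $p$-stable, then it is $p$-stable with a linear rate.
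\item[(ii)] A finite index subgroup of $\Gamma$ is $p$-stable if and only if $\Gamma$ is.
\item[(iii)] Suppose that $\Gamma$ is residually finite and amenable, or that $\Gamma$ is virtually solvable. Then $\Gamma$ is $p$-stable if and only if it is virtually cyclic.
\end{itemize}
\end{thmnn}

We also show that no lattice in $SL_2(\C)$ is $p$-stable, and that only countably many finitely generated residually finite groups are.

Section \ref{sec:prelim} contains the definitions, an iteration lemma and the index theory that we need. Parts (i) and (ii) are proved in Section \ref{sec:linear}. In Section \ref{sec:main} we establish the spectral gap and use it to prove part (iii). An estimate for holomorphic families of operators is deferred to the Appendix.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma$ is a finitely generated group and $p\in(1,\infty)$ is fixed. Finite groups count as virtually cyclic. Representations are unitary unless we say otherwise. Once a finite generating set $S$ is chosen, $|g|$ denotes the word length with respect to $S\cup S^{-1}$.

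For a matrix $x$ we write $\|x\|$ for the operator norm, and $\|x\|_q=(\Tr|x|^q)^{1/q}$ for $q\geq1$, where $\Tr$ is the unnormalised trace. We use the standard relations
\[
\|axb\|_q\leq\|a\|\|x\|_q\|b\|,\qquad \|xy\|_q\leq\|x\|_{2q}\|y\|_{2q},\qquad \|x\ot1_m\|_q=m^{1/q}\|x\|_q,
\]
as well as $\|x\|\leq\|x\|_{q'}\leq\|x\|_q$ for $q\leq q'$.

\subsection*{Stability}

For a map $f:\Gamma\to U(k)$ and non-empty finite sets $\Omega,\Sigma\subset\Gamma$ put
\[
\df_\Omega(f)=\max_{g,h\in\Omega}\|f(gh)-f(g)f(h)\|_p,\qquad
\dist_\Sigma(f)=\min_\rho\max_{g\in\Sigma}\|f(g)-\rho(g)\|_p,
\]
where $\rho$ runs over the compact set of homomorphisms $\Gamma\to U(k)$.

\begin{defin}
The group $\Gamma$ is \emph{$p$-stable} if for every finite $\Sigma$ and every $\eta>0$ there are a finite $\Omega$ and $\delta>0$ such that, for all $k\in\N$ and $f:\Gamma\to U(k)$,
\[
\df_\Omega(f)\leq\delta\ \Longrightarrow\ \dist_\Sigma(f)\leq\eta .
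\]
It is \emph{linearly $p$-stable} if for every finite $\Sigma$ there are a finite $\Omega$ and $C,\delta>0$ such that, for all $k$ and $f$,
\[
\df_\Omega(f)\leq\delta\ \Longrightarrow\ \dist_\Sigma(f)\leq C\df_\Omega(f).
\]
\end{defin}

The first condition is equivalent to the usual one formulated with sequences of maps.

Let $S$ be a finite generating set and let $\theta\geq0$. We call a map $\phi:\Gamma\to M_k(\C)$ \emph{$\theta$-multiplicative} if $\phi(1)=1$ and, for all $g,h\in\Gamma$,
\[
\|\phi(g)\|\leq1,\qquad \phi(g^{-1})=\phi(g)^*,\qquad \|\phi(gh)-\phi(g)\phi(h)\|_p\leq\theta|g||h|.
\]
The next lemma is a form of the iteration used by Kazhdan in \cite{Ka}, and of the defect diminishing argument of \cite{DGLT,GG}.

\begin{lemma}\label{lem:iter}
Suppose that for every finite generating set $S$ there are a finite $\Omega\subset\Gamma$ and numbers $C,\delta>0$, $\alpha>1$ with the following property. Whenever $0<\e\leq\delta$ and $f:\Gamma\to U(k)$ satisfies $\df_\Omega(f)\leq\e$, there is a $C\e^\alpha$-multiplicative map $\phi:\Gamma\to M_k(\C)$ with
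\[
\|\phi(s)-f(s)\|_p\leq C\e,\qquad s\in S.
\]
Then $\Gamma$ is linearly $p$-stable.
\end{lemma}

\begin{proof}
Given $\Sigma$, choose $S\supset\Sigma$ and put $L=\max_{g\in\Omega}|g|$. Decrease $\delta$ so that $\delta\leq1$ and $8CL^2\delta^{\alpha-1}\leq\frac12$. Let $f,\e,\phi$ be as in the statement, and write $\phi(g)=f_1(g)|\phi(g)|$ with $f_1(g)$ unitary. Since $0\leq1-t\leq1-t^2$ for $t\in[0,1]$,
\[
\|f_1(g)-\phi(g)\|_p=\big\|1-|\phi(g)|\big\|_p\leq\|1-\phi(g^{-1})\phi(g)\|_p\leq C\e^\alpha|g|^2 .
\]
Hence for all $g,h\in\Gamma$
\begin{equation}\label{eq:allpairs}
\|f_1(gh)-f_1(g)f_1(h)\|_p\leq C\e^\alpha\big(|gh|^2+|g||h|+|g|^2+|h|^2\big)\leq2C\e^\alpha(|g|+|h|)^2 .
\end{equation}
Thus $\df_\Omega(f_1)\leq\e/2$, and $\|f_1(s)-f(s)\|_p\leq2C\e$ for $s\in S$.

Repeat the construction with $(f_1,\e/2)$ in place of $(f,\e)$, and so on. This gives maps $f_j:\Gamma\to U(k)$, and a subsequence converges pointwise to a map $\rho$. The map $f_{j+1}$ satisfies \eqref{eq:allpairs} with $2^{-j}\e$ in place of $\e$, so $\rho$ is a homomorphism. Moreover $\|\rho(s)-f(s)\|_p\leq4C\e$ for $s\in S$. Now take $\e=\df_\Omega(f)$, or let $\e\to0$ if this number is zero.
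\end{proof}

\subsection*{Cocycles}

Let $F$ be the free group on a finite generating set $S$, and let $N$ be the kernel of $F\to\Gamma$. Let $\pi$ be a representation of $\Gamma$ on $H$, not necessarily unitary. Each $x\in H^S$ determines a unique map $b_x:F\to H$ with
\[
b_x(s)=x_s\quad(s\in S),\qquad b_x(vw)=b_x(v)+\pi(v)b_x(w)\quad(v,w\in F).
\]
We identify the space of $1$-cocycles of $\Gamma$ with
\[
Z^1(\pi)=\{x\in H^S: b_x(r)=0\text{ for all }r\in N\}.
\]
The coboundaries form the range of
\[
D_\pi:H\to H^S,\qquad D_\pi\xi=(\pi(s)\xi-\xi)_{s\in S},
\]
and $H^1(\Gamma,\pi)=Z^1(\pi)/\ran D_\pi$. We write $b_1(\Gamma)=\dim H^1(\Gamma,\C)$.

For $r\in N$ we have $b_x(r)=\pi(J_r)x$, where $J_r$ is the row of Fox derivatives of $r$. Its entries lie in $\Z\Gamma$ and do not depend on $\pi$. Given a finite set $R\subset N$, we let $J$ be the matrix with rows $J_r$, $r\in R$, and put $J_\pi=\pi(J):H^S\to H^R$. Then
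\[
\ran D_\pi\subset Z^1(\pi)\subset\ker J_\pi .
\]

\subsection*{Induction and traces}

Let $\Lambda\subset\Gamma$ be a subgroup of finite index $d$. Put $X=\Gamma/\Lambda$ and let $o\in X$ be the trivial coset. Choose coset representatives $t_x$, $x\in X$, with $t_o=1$, and set
\[
\beta(g,x)=t_{gx}^{-1}gt_x\in\Lambda,\qquad\text{so that}\qquad\beta(gh,x)=\beta(g,hx)\beta(h,x).
\]
Any map $f:\Lambda\to U(k)$ induces a map from $\Gamma$ to the unitaries of $\ell^2(X)\ot\C^k$, namely
\[
(\Ind f)(g)(\delta_x\ot\xi)=\delta_{gx}\ot f(\beta(g,x))\xi .
\]
Estimating the $d$ blocks separately gives
\begin{equation}\label{eq:ind}
\df_\Omega(\Ind f)\leq d\cdot\df_{\beta(\Omega\times X)}(f).
\end{equation}

A \emph{residual chain} in $\Gamma$ is a decreasing sequence $(\Gamma_n)$ of normal subgroups of finite index with trivial intersection. We denote by $\lambda$ and $\lambda_n$ the representations of $\Gamma$ on $\ell^2(\Gamma)$ and $\ell^2(\Gamma/\Gamma_n)$. The canonical trace $\tau$ of $C^*(\Gamma)$ is extended to matrices by summing over the diagonal.

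The following consequence of two classical theorems is used only for part (iii) of the main theorem. The idea of comparing traces of cohomological projections by means of the Baum--Connes conjecture is due to Li, Nowak and Pooya (\cite{LNP}).

\begin{lemma}\label{lem:index}
Let $\Gamma$ be amenable, with a residual chain $(\Gamma_n)$, and let $e$ be a projection in a matrix algebra over $C^*(\Gamma)$. Then $\rank\lambda_n(e)=[\Gamma:\Gamma_n]\,\tau(e)$ for all large $n$.
\end{lemma}

\begin{proof}
By the theorem of Higson and Kasparov (\cite{HK}), the Baum--Connes assembly map of an amenable group is onto. Thus $[e]\in K_0(C^*(\Gamma))$ is the index of a class $a\in K_0^\Gamma(Y)$, for some proper cocompact $\Gamma$-CW-complex $Y$. The stabilisers of points of $Y$ are finite and fall into finitely many conjugacy classes. So for large $n$ the normal subgroup $\Lambda=\Gamma_n$ acts freely and cocompactly on $Y$.

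Let $d=[\Gamma:\Lambda]$ and consider the homomorphism
\[
\iota:C^*(\Gamma)\to M_d(C^*(\Lambda)),\qquad \iota(g)=\sum_{x\in X}e_{gx,x}\ot\beta(g,x),
\]
where $e_{y,x}$ are the matrix units. On $K_0$ it is the restriction of modules from $C^*(\Gamma)$ to $C^*(\Lambda)$. Hence $[\iota(e)]$ is the index of $a$, viewed as an element of $K_0^\Lambda(Y)$.

Atiyah's $L^2$-index theorem (\cite{At}, see also \cite{CM}) states that the canonical trace and the trivial character of $C^*(\Lambda)$ agree on indices coming from a free cocompact $\Lambda$-complex. After composition with $\iota$, these two traces become $d\tau$ and $\Tr\circ\lambda_n$ respectively.
\end{proof}

\section{Linear stability and finite index subgroups}\label{sec:linear}

We begin with part (i) of the main theorem. The point of the proof is that a normalised partial trace contracts a Schatten norm more strongly when the exponent is smaller.

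\begin{thm}\label{thm:linear}
Every finitely generated $p$-stable group is linearly $p$-stable.
\end{thm}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:iter}. Given $S$, choose $\Omega$ and $\delta$ so that $\df_\Omega\leq\delta$ implies $\dist_S\leq1$. Put $q=\max(1,p/2)$, so that $q<p\leq2q$.

Let $0<\e\leq\delta$ and let $f:\Gamma\to U(k)$ satisfy $\df_\Omega(f)\leq\e$. Set $m=\lfloor(\delta/\e)^p\rfloor$. Then
\[
m^{-1/p}\leq2\e/\delta,\qquad \df_\Omega(f\ot1_m)=m^{1/p}\df_\Omega(f)\leq\delta .
\]
So there is a representation $\rho$ on $\C^k\ot\C^m$ with $\|\rho(s)-f(s)\ot1\|_p\leq1$ for $s\in S$.

Let $E=\mathrm{id}\ot\frac1m\Tr:M_k\ot M_m\to M_k$. The matrix $E(x)\ot1$ is the average of $(1\ot v)x(1\ot v)^*$ over $v\in U(m)$. Therefore, for every $l\geq1$,
\begin{equation}\label{eq:E}
m^{1/l}\|E(x)\|_l=\|E(x)\ot1\|_l\leq\|x\|_l .
\end{equation}
Define
\[
\phi(g)=E(\rho(g)),\qquad y(g)=\rho(g)-\phi(g)\ot1 .
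\]
The values of $\phi$ are contractions, $\phi(1)=1$ and $\phi(g^{-1})=\phi(g)^*$. By \eqref{eq:E},
\[
\|\phi(s)-f(s)\|_p\leq m^{-1/p}\leq2\e/\delta,\qquad s\in S .
\]

Write $g$ as a word of length $|g|$, and let $a$ be the corresponding product of the matrices $f(s)^{\pm1}$. Then $x=\rho(g)-a\ot1$ satisfies $\|x\|_p\leq|g|$. Since $y(g)=x-E(x)\ot1$, we get $\|y(g)\|_p\leq2|g|$. As $E(y(g))=0$ and $E$ is an $M_k$-bimodule map,
\[
\phi(gh)-\phi(g)\phi(h)=E\big(y(g)y(h)\big).
\]
We estimate this using \eqref{eq:E} with $l=q$:
\begin{align*}
\|E(y(g)y(h))\|_p&\leq\|E(y(g)y(h))\|_q\leq m^{-1/q}\|y(g)\|_{2q}\|y(h)\|_{2q}\\
&\leq m^{-1/q}\|y(g)\|_p\|y(h)\|_p\leq4(2\e/\delta)^{p/q}|g||h| .
\end{align*}
Lemma \ref{lem:iter} now applies with $\alpha=p/q>1$.
\end{proof}

We have not assumed that $\Gamma$ is finitely presented. Nevertheless finitely many relations control all its approximate representations.

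\begin{cor}\label{cor:relators}
Let $\Gamma$ be $p$-stable, with a finite generating set $S$. There are a finite set $R\subset N$ and $C,\delta>0$ with the following property. For every homomorphism $u:F\to U(k)$ with $\max_{r\in R}\|u(r)-1\|_p\leq\delta$ there is a representation $\rho:\Gamma\to U(k)$ such that
\[
\max_{s\in S}\|u(s)-\rho(s)\|_p\leq C\max_{r\in R}\|u(r)-1\|_p .
\]
In particular there are only countably many finitely generated residually finite $p$-stable groups, up to isomorphism.
\end{cor}

\begin{proof}
Take $\Omega,C,\delta$ from the definition of linear stability, with $\Sigma=S$. Choose a lift $\hat g\in F$ of each $g\in\Gamma$, with $\hat s=s$ for $s\in S$, and put
\[
R=\{\hat g\,\hat h\,(\widehat{gh})^{-1}:g,h\in\Omega\}.
\]
The map $f(g)=u(\hat g)$ has $\df_\Omega(f)=\max_{r\in R}\|u(r)-1\|_p$, which gives the first claim.

It follows that every finite-dimensional representation of $\langle S\mid R\rangle$ factors through $\Gamma$. A residually finite $\Gamma$ is therefore the largest residually finite quotient of this finitely presented group.
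\end{proof}

Next we recall the obstruction classes of \cite{DGLT}. Consider maps $f_n:\Gamma\to U(k_n)$ and positive numbers $\e_n\to0$ such that $\|f_n(gh)-f_n(g)f_n(h)\|_p=O(\e_n)$ for each pair $g,h$. Let $V$ be the ultraproduct of the Banach spaces $(M_{k_n},\|\cdot\|_p)$ along a free ultrafilter. Conjugation by $(f_n(g))_n$ defines an action of $\Gamma$ on $V$, and
\[
c(g,h)=\Big(\e_n^{-1}\big(f_n(g)f_n(h)f_n(gh)^*-1\big)\Big)_n
\]
is a $2$-cocycle with values in $V$. The stability proofs in \cite{DGLT,LO} rest on the vanishing of the classes of these cocycles. That condition is in fact necessary.

\begin{cor}
If $\Gamma$ is $p$-stable, then every cocycle $c$ as above is a coboundary.
\end{cor}

\begin{proof}
By Theorem \ref{thm:linear} there are representations $\rho_n$ such that $\|f_n(g)-\rho_n(g)\|_p=O(\e_n)$ for $g$ in a finite symmetric generating set containing $1$. The same then holds for every $g$. Define $a(g)=(a_n(g))_n\in V$ by $f_n(g)=(1+\e_na_n(g))\rho_n(g)$. Expanding to first order in $\e_n$ gives
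\[
c(g,h)=a(g)+g\cdot a(h)-a(gh).\qedhere
\]
\end{proof}

To pass between a group and a subgroup we replace the partial trace by a compression.

\begin{lemma}\label{lem:compress}
Let $S$ be a finite generating set of $\Gamma$, let $\rho$ be a representation on a finite-dimensional space $H$, and let $f:\Gamma\to U(k)$ be a map. Suppose that $T:\C^k\to H$ is an isometry with
\[
\|\rho(s)T-Tf(s)\|_p\leq\eta,\qquad s\in S.
\]
Then $\phi(g)=T^*\rho(g)T$ is $\eta^2$-multiplicative, and $\|\phi(s)-f(s)\|_p\leq\eta$ for $s\in S$.
\end{lemma}

\begin{proof}
By unitary invariance we also have $\|\rho(s)^{-1}T-Tf(s)^{-1}\|_p\leq\eta$. Hence for each $g$ there is a unitary $a$ with $\|\rho(g)T-Ta\|_p\leq\eta|g|$. So $y(g)=(1-TT^*)\rho(g)T$ satisfies $\|y(g)\|_p\leq\eta|g|$. The multiplicativity estimate follows from
\[
\phi(gh)-\phi(g)\phi(h)=y(g^{-1})^*y(h),
\]
and the remaining assertions are immediate.
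\end{proof}

\begin{thm}\label{thm:comm}
Let $\Lambda$ be a subgroup of finite index in a finitely generated group $\Gamma$. Then $\Lambda$ is $p$-stable if and only if $\Gamma$ is.
\end{thm}

\begin{proof}
We keep the notation $d,X,o,t_x,\beta$ of Section \ref{sec:prelim}. In each direction the group assumed to be stable is linearly stable, by Theorem \ref{thm:linear}.

Assume that $\Gamma$ is $p$-stable, and let $S$ be a finite generating set of $\Lambda$. Take $\Omega,C,\delta$ from the linear stability of $\Gamma$, with $\Sigma=S$. Let $f:\Lambda\to U(k)$ satisfy $\df_{\beta(\Omega\times X)}(f)\leq\e\leq\delta/d$. By \eqref{eq:ind} there is a representation $\rho$ of $\Gamma$ with
\[
\|\rho(s)-(\Ind f)(s)\|_p\leq Cd\e,\qquad s\in S.
\]
The isometry $T\xi=\delta_o\ot\xi$ satisfies $(\Ind f)(s)T=Tf(s)$ for $s\in S$. Thus Lemma \ref{lem:compress} applies to $\rho|_\Lambda$ with $\eta=Cd\e$. By Lemma \ref{lem:iter}, with $\alpha=2$, the group $\Lambda$ is $p$-stable.

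Assume now that $\Lambda$ is $p$-stable, and let $S$ be a finite generating set of $\Gamma$. Take $\Omega_0,C,\delta$ from the linear stability of $\Lambda$, with $\Sigma=\beta(S\times X)$, and put
\[
\Omega=\Omega_0\cup S\cup\Sigma\cup\{t_x:x\in X\}.
\]
Let $f:\Gamma\to U(k)$ satisfy $\df_\Omega(f)\leq\e\leq\delta$. There is a representation $\sigma$ of $\Lambda$ within $C\e$ of $f$ on $\Sigma$. Put
\[
\rho=\Ind\sigma,\qquad T\xi=d^{-1/2}\sum_{x\in X}\delta_x\ot f(t_x)^*\xi .
\]
Then $\rho$ is a representation of $\Gamma$ and $T$ is an isometry. For $s\in S$, the block of $\rho(s)T-Tf(s)$ indexed by $sx$ equals
\[
d^{-1/2}f(t_{sx})^*\Big(f(t_{sx})\sigma(\beta(s,x))-f(s)f(t_x)\Big)f(t_x)^* .
\]
Since $t_{sx}\beta(s,x)=st_x$, the expression in brackets has $p$-norm at most $(C+2)\e$. So Lemma \ref{lem:compress} applies with $\eta=d^{1/2}(C+2)\e$, and Lemma \ref{lem:iter} shows that $\Gamma$ is $p$-stable.
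\end{proof}

\section{Cocycles of stable groups and the amenable case}\label{sec:main}

We now study the restrictions that a linear rate places on $1$-cocycles.

\subsection*{A uniform spectral gap}

\begin{prop}\label{prop:gap}
Let $\Gamma$ be $p$-stable, with a finite generating set $S$, and let $R$ be as in Corollary \ref{cor:relators}. There is $c>0$ such that, for every representation $\pi$ on a finite-dimensional space $H$,
\[
\|J_\pi x\|\geq c\,\dist(x,Z^1(\pi)),\qquad x\in H^S .
\]
Thus $\ker J_\pi=Z^1(\pi)$, and all non-zero singular values of $J_\pi$ are at least $c$.
\end{prop}

\begin{proof}
Let $\rho=\pi\oplus1$, acting on $H\oplus\C$. For $\xi\in H$ put
\[
A(\xi)=\begin{pmatrix}0&\xi\\-\xi^*&0\end{pmatrix}.
\]
Then $\|A(\xi)\|_p\leq2\|\xi\|$ and $\rho(g)A(\xi)\rho(g)^{-1}=A(\pi(g)\xi)$.

Fix $x\in H^S$. For $t>0$ define a representation $u_t$ of $F$ by $u_t(s)=\exp(tA(x_s))\rho(s)$. For each $w\in F$ we have, as $t\to0$,
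\[
u_t(w)=\big(1+tA(b_x(w))+O(t^2)\big)\rho(w).
\]
Hence $\max_{r\in R}\|u_t(r)-1\|_p\leq2t\|J_\pi x\|+O(t^2)$. For small $t$, Corollary \ref{cor:relators} gives representations $\rho_t$ of $\Gamma$ with
\[
\|\rho_t(s)-u_t(s)\|_p\leq2Ct\|J_\pi x\|+O(t^2),\qquad s\in S .
\]
The constants implicit in $O(t^2)$ may depend on $\pi$ and $x$, but $C$ does not.

For each $g\in\Gamma$ the matrices $Y_t(g)=t^{-1}(\rho_t(g)\rho(g)^{-1}-1)$ remain bounded as $t\to0$. Along a suitable sequence they converge, for all $g$, to matrices $Y(g)$. Multiplicativity of $\rho_t$ and the last estimate give
\[
Y(gh)=Y(g)+\rho(g)Y(h)\rho(g)^{-1},\qquad \|Y(s)-A(x_s)\|_p\leq2C\|J_\pi x\| .
\]
The upper right corner of $Y$ is therefore a cocycle for $\pi$, at distance at most $2C|S|^{1/2}\|J_\pi x\|$ from $x$.
\end{proof}

Here is a first application, which needs only one-dimensional representations.

\begin{cor}
Suppose that $\Gamma$ has a finite index subgroup $\Lambda$ with $b_1(\Lambda)\geq2$ which maps onto $\Z$ with finitely generated kernel. Then $\Gamma$ is not $p$-stable. In particular no lattice in $SL_2(\C)$ is $p$-stable.
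\end{cor}

\begin{proof}
By Theorem \ref{thm:comm} we may assume that $\Lambda=\Gamma$. Let $\varphi:\Gamma\to\Z$ be the surjection, let $K$ be its kernel and choose $t$ with $\varphi(t)=1$. For $|z|=1$ put $\chi_z(g)=z^{\varphi(g)}$.

If $\Gamma$ is $p$-stable, Proposition \ref{prop:gap} and the continuity of singular values show that $\rank J_{\chi_z}$ does not depend on $z$. So $\dim Z^1(\chi_z)=b_1(\Gamma)\geq2$ for all $z$.

On the other hand, a cocycle $b$ for $\chi_z$ restricts to a homomorphism $K\to\C$ satisfying $b(tgt^{-1})=zb(g)$. The space $\mathrm{Hom}(K,\C)$ is finite-dimensional, so this restriction must vanish for all but finitely many $z$. In that case $b$ is determined by $b(t)$, and $\dim Z^1(\chi_z)\leq1$. This is a contradiction.

By the work of Agol and Wise (\cite{Ag,Wi}, see \cite{AFW}), every finite volume hyperbolic $3$-manifold has a finite cover which fibres over the circle and has first Betti number at least $2$. Lattices in $SL_2(\C)$ are virtually torsion-free, so the last assertion follows.
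\end{proof}

\subsection*{Passing to infinite-dimensional representations}

For a residually finite amenable group, the gap places the projection onto the cocycles in a matrix algebra over $C^*(\Gamma)$. This projection is a close relative of the higher Kazhdan projections of \cite{LNP}.

\begin{prop}\label{prop:betti}
Let $\Gamma$ be infinite, amenable and $p$-stable, with a residual chain $(\Gamma_n)$. Then $b_1(\Gamma_n)=1$ for all large $n$.
\end{prop}

\begin{proof}
The representation $\bigoplus_n\lambda_n$ weakly contains $\lambda$, so by amenability it is faithful on $C^*(\Gamma)$. By Proposition \ref{prop:gap}, the spectrum of $J^*J$ in $M_{|S|}(C^*(\Gamma))$ lies in $\{0\}\cup[c^2,\infty)$. Its spectral projection $e$ at $0$ therefore belongs to this algebra. For every representation $\pi$, the operator $\pi(e)$ is the projection onto $\ker J_\pi$.

Let $r\in N$. Since $\ker J_{\lambda_n}=Z^1(\lambda_n)$, we have $\lambda_n(J_re)=0$ for all $n$, and hence $J_re=0$. It follows that $\ker J_\pi=Z^1(\pi)$ for every representation $\pi$, in particular for $\pi=\lambda$.

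By the theorem of Cheeger and Gromov (\cite{CG}), the reduced first $\ell^2$-cohomology of an infinite amenable group vanishes. So $Z^1(\lambda)$ is the closure of $\ran D_\lambda$. The operator $D_\lambda$ is injective, because $\Gamma$ is infinite. Its polar decomposition gives a column $v$ over the group von Neumann algebra with $v^*v=1$ and $vv^*=\lambda(e)$. Thus $\tau(e)=1$.

Lemma \ref{lem:index} now yields $\dim Z^1(\lambda_n)=[\Gamma:\Gamma_n]$ for large $n$. As $\rank D_{\lambda_n}=[\Gamma:\Gamma_n]-1$, the space $H^1(\Gamma,\lambda_n)$ is one-dimensional. By Shapiro's lemma it is isomorphic to $H^1(\Gamma_n,\C)$.
\end{proof}

\subsection*{Twisting by non-unitary characters}

A homomorphism onto $\Z$ allows us to turn the gap for $J_\pi$ into a gap for $D_\pi$.

\begin{prop}\label{prop:relative}
Let $\Gamma$ be $p$-stable and let $\varphi:\Gamma\to\Z$ be a surjective homomorphism with kernel $K$. Let $S$ be a finite generating set containing an element $t$ with $\varphi(t)=1$. There is $\kappa>0$ with the following property. If $\pi$ is a representation on a finite-dimensional space $H$ which has no non-zero $K$-fixed vectors and satisfies $H^1(\Gamma,\pi)=0$, then
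\[
\|D_\pi\xi\|\geq\kappa\|\xi\|,\qquad\xi\in H .
\]
\end{prop}

\begin{proof}
Take $R$ and $c$ from Proposition \ref{prop:gap}. For $w\in\C$ the formula $\pi_w(g)=e^{iw\varphi(g)}\pi(g)$ defines a representation of $\Gamma$, in general not unitary. The operators $D(w)=D_{\pi_w}$ and $J(w)=J_{\pi_w}$ are entire functions of $w$. We check conditions (a)--(d) of Lemma A.1.

(a) We have $J(w)D(w)=0$. A vector in $\ker D(w)$ is fixed by $\pi_w(\Gamma)$, hence by $\pi(K)$. So $D(w)$ is injective.

(b) Since $H^1(\Gamma,\pi)=0$, we have $Z^1(\pi)=\ran D(0)$. The required inequality is then Proposition \ref{prop:gap}.

(c) Write $J$ as a finite sum $\sum_gB_g\ot g$ with scalar matrices $B_g$. For $|w|\leq1$,
\[
\|J(w)-J(0)\|\leq M|w|,\qquad M=1+\sum_g\|B_g\|\,|\varphi(g)|\,e^{|\varphi(g)|}.
\]
So (c) holds with $r=\min(1,c/(2M))$. This number does not depend on $\pi$.

(d) For $|w|\leq1$,
\[
\|D(w)\xi\|\geq\|e^{iw}\pi(t)\xi-\xi\|\geq|e^{-\im w}-1|\,\|\xi\|\geq\tfrac12|\im w|\,\|\xi\| .
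\]

Lemma A.1 gives the claim with $\kappa=r/8$.
\end{proof}

\subsection*{The classification}

\begin{thm}\label{thm:amenable}
A finitely generated residually finite amenable group is $p$-stable if and only if it is virtually cyclic.
\end{thm}

\begin{proof}
The trivial group and $\Z$ are clearly $p$-stable. By Theorem \ref{thm:comm} so is every virtually cyclic group.

Conversely, let $\Gamma$ be infinite, amenable and $p$-stable, with a residual chain $(\Gamma_n)$. By Proposition \ref{prop:betti} and Theorem \ref{thm:comm} we may replace $\Gamma$ by a term of the chain and assume that
\[
b_1(\Gamma)=b_1(\Gamma_n)=1\qquad\text{for all }n.
\]
In particular there is a surjection $\varphi:\Gamma\to\Z$. Let $K,S,\kappa$ be as in Proposition \ref{prop:relative}. It suffices to show that $K$ is finite.

Let $P_n$ be the projection of $\ell^2(\Gamma/\Gamma_n)$ onto the $K$-fixed vectors. It commutes with $\lambda_n$, since $K$ is normal. Let $\pi_n$ be the restriction of $\lambda_n$ to $\ker P_n$. By Shapiro's lemma $H^1(\Gamma,\lambda_n)$ is one-dimensional. The constant functions, which are orthogonal to $\ker P_n$, already contribute a direct summand of dimension $b_1(\Gamma)=1$. Hence $H^1(\Gamma,\pi_n)=0$, and Proposition \ref{prop:relative} gives
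\begin{equation}\label{eq:final}
\kappa\|(1-P_n)\zeta\|\leq\|D_{\lambda_n}(1-P_n)\zeta\|\leq\|D_{\lambda_n}\zeta\|,\qquad\zeta\in\ell^2(\Gamma/\Gamma_n).
\end{equation}

By amenability there is a finitely supported unit vector $\xi\in\ell^2(\Gamma)$ with $\|D_\lambda\xi\|\leq\kappa/2$. Put $\xi_n=\sum_g\xi(g)\delta_{g\Gamma_n}$. For large $n$ we have $\|\xi_n\|=1$ and $\|D_{\lambda_n}\xi_n\|=\|D_\lambda\xi\|$. Then \eqref{eq:final} gives $\|(1-P_n)\xi_n\|\leq\frac12$, so $\|P_n\xi_n\|\geq\frac12$.

Let $K_n$ be the image of $K$ in $\Gamma/\Gamma_n$. The operator $P_n$ averages over $K_n$, so $\|P_n\delta_{g\Gamma_n}\|=|K_n|^{-1/2}$ for every $g$. Thus
\[
\tfrac12\leq\|P_n\xi_n\|\leq|K_n|^{-1/2}\sum_g|\xi(g)|,
\]
and the orders $|K_n|$ are bounded. Every finite subset of $K$ injects into $K_n$ for large $n$. Therefore $K$ is finite.
\end{proof}

The next corollary completes the proof of the theorem stated in the introduction.

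\begin{cor}\label{cor:solvable}
If $\Gamma$ is finitely generated, amenable and $p$-stable, then every residually finite quotient of $\Gamma$ is virtually cyclic. A finitely generated virtually solvable group is $p$-stable if and only if it is virtually cyclic.
\end{cor}

\begin{proof}
Let $Q$ be the largest residually finite quotient of $\Gamma$. Finitely generated linear groups are residually finite by Malcev's theorem, so every finite-dimensional representation of $\Gamma$ factors through $Q$. By pulling back maps from $Q$ to $\Gamma$ we see that $Q$ is $p$-stable. By Theorem \ref{thm:amenable} it is virtually cyclic, and so are its quotients.

For the second assertion, Theorem \ref{thm:comm} lets us assume that $\Gamma$ is solvable and $p$-stable. Let $(\Gamma^{(i)})_{i\geq0}$ be its derived series. If $\Gamma/\Gamma^{(i)}$ is virtually cyclic, then $\Gamma/\Gamma^{(i+1)}$ is finitely generated and virtually metabelian. Such groups are residually finite by a theorem of P.~Hall (\cite{Ha}). So $\Gamma/\Gamma^{(i+1)}$ is virtually cyclic by the first assertion, and we conclude by induction.
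\end{proof}

\begin{remark}
The obstruction in Theorem \ref{thm:amenable} need not be visible in any single finite-dimensional representation. Consider $\Gamma=\langle a,t\mid tat^{-1}=a^2\rangle$. This presentation is aspherical, so $H^2(\Gamma,\pi)$ is the cokernel of the row $\pi(t-1-a,\ 1-a^2)$.

Let $H_1\subset H_2$ be the spaces of vectors fixed by $a$ and by $a^2$ respectively. The restriction $W$ of $\pi(t)^{-1}$ to $H_2$ is an isometry with range $H_1$, and $1+\pi(a)^{-1}=2WW^*$ on $H_2$. Hence a vector $\xi$ is orthogonal to the range of the row exactly when $\xi\in H_2$ and $W^*\xi=\frac12\xi$.

In finite dimensions $W$ is unitary, so $H^2(\Gamma,\pi)=0$. On $\ell^2(\Gamma/\langle a^2\rangle)$, however, $W$ is a proper isometry. There $\xi=\sum_{j\geq0}2^{-j}W^j\xi_0$ is a non-zero solution for every non-zero $\xi_0\in\ker W^*$.
\end{remark}

\begin{remark}
We do not know whether residual finiteness can be dropped from Theorem \ref{thm:amenable}. By Corollary \ref{cor:solvable}, a counterexample would contain a non-trivial element on which all sequences of approximate representations tend to $1$. It would thus be an amenable group that is not approximable in the Schatten $p$-norm.

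The proof of Theorem \ref{thm:linear} does not cover $p=1$ or $p=\infty$. For $p=\infty$ parts (ii) and (iii) of the main theorem are false: the Klein bottle group is stable in the operator norm (\cite{ESS}), while $\Z^2$ is not (\cite{Vo}).
\end{remark}

\section*{Appendix}

Here we prove the estimate used in Proposition \ref{prop:relative}. The use of the factor $r^2-w^2$ in its last step is a classical device of complex analysis.

\begin{lemA}
Let $H_0,H_1,H_2$ be finite-dimensional Hilbert spaces and let $c,r>0$. Let $D(w):H_0\to H_1$ and $J(w):H_1\to H_2$ be holomorphic in a neighbourhood of the disc $|w|\leq r$. Suppose that for all $w$ in this disc:
\begin{itemize}
\item[(a)] $J(w)D(w)=0$ and $D(w)$ is injective;
\item[(b)] $\|J(0)x\|\geq c\,\dist(x,\ran D(0))$ for $x\in H_1$;
\item[(c)] $\|J(w)-J(0)\|\leq c/2$;
\item[(d)] $\|D(w)\xi\|\geq\frac12|\im w|\,\|\xi\|$ for $\xi\in H_0$.
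\end{itemize}
Then $\|D(0)\xi\|\geq\frac r8\|\xi\|$ for all $\xi\in H_0$.
\end{lemA}

\begin{proof}
Let $P$ be the orthogonal projection onto $Z=\ran D(0)$. Take $x\in\ran D(w)$ and write $x=x'+x''$ with $x'=Px$. By (a) we have $J(w)x=0$ and $J(0)x'=0$. So (b) and (c) give
\[
\tfrac c2\|x''\|\leq\|J(w)x''\|=\|J(w)x'\|\leq\tfrac c2\|x'\| .
\]
Hence
\begin{equation}\tag{A.1}\label{eq:graph}
\|x\|\leq2\|Px\|,\qquad x\in\ran D(w).
\end{equation}
In particular $PD(w):H_0\to Z$ is injective. The two spaces have the same dimension, so this map is invertible, and its inverse is holomorphic near the closed disc.

Fix $\xi_0\in H_0$ and put $\xi(w)=(PD(w))^{-1}D(0)\xi_0$, so that $\xi(0)=\xi_0$. By (d) and \eqref{eq:graph},
\[
|\im w|\,\|\xi(w)\|\leq2\|D(w)\xi(w)\|\leq4\|D(0)\xi_0\| .
\]
On the circle $|w|=r$ we have $|r^2-w^2|=2r|\im w|$. Therefore, on this circle,
\[
\|(r^2-w^2)\xi(w)\|\leq8r\|D(0)\xi_0\| .
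\]
By the maximum principle the same bound holds at $w=0$, that is, $r^2\|\xi_0\|\leq8r\|D(0)\xi_0\|$.
\end{proof}

\begin{thebibliography}{DGLT}

\bibitem[Ag]{Ag} I.~Agol, The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves and J.~Manning), \emph{Doc. Math.} \textbf{18} (2013).

\bibitem[AFW]{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem[At]{At} M.~F.~Atiyah, Elliptic operators, discrete groups and von Neumann algebras, \emph{Ast\'erisque} \textbf{32--33} (1976).

\bibitem[BLSW]{BLSW} U.~Bader, A.~Lubotzky, R.~Sauer and S.~Weinberger, Stability and instability of lattices in semisimple groups, \emph{J. Anal. Math.} \textbf{151} (2023).

\bibitem[BLT]{BLT} O.~Becker, A.~Lubotzky and A.~Thom, Stability and invariant random subgroups, \emph{Duke Math. J.} \textbf{168} (2019).

\bibitem[CM]{CM} I.~Chatterji and G.~Mislin, Atiyah's $L^2$-index theorem, \emph{Enseign. Math.} \textbf{49} (2003).

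\bibitem[CG]{CG} J.~Cheeger and M.~Gromov, $L_2$-cohomology and group cohomology, \emph{Topology} \textbf{25} (1986).

\bibitem[DGLT]{DGLT} M.~De Chiffre, L.~Glebsky, A.~Lubotzky and A.~Thom, Stability, cohomology vanishing, and nonapproximable groups, \emph{Forum Math. Sigma} \textbf{8} (2020).

\bibitem[ESS]{ESS} S.~Eilers, T.~Shulman and A.~P.~W.~S{\o}rensen, $C^*$-stability of discrete groups, \emph{Adv. Math.} \textbf{373} (2020).

\bibitem[GG]{GG} M.~A.~Garc\'ia Morales and L.~Glebsky, Property of defect diminishing and stability, \emph{Int. Electron. J. Algebra} \textbf{31} (2022).

\bibitem[Gl1]{Gl1} F.~Glebe, Frobenius non-stability of nilpotent groups, \emph{Adv. Math.} \textbf{428} (2023).

\bibitem[Gl2]{Gl2} F.~Glebe, arXiv preprint on cup products as obstructions to Frobenius stability, 2023.

\bibitem[HS]{HS} D.~Hadwin and T.~Shulman, Stability of group relations under small Hilbert--Schmidt perturbations, \emph{J. Funct. Anal.} \textbf{275} (2018).

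\bibitem[Ha]{Ha} P.~Hall, On the finiteness of certain soluble groups, \emph{Proc. London Math. Soc. (3)} \textbf{9} (1959).

\bibitem[HK]{HK} N.~Higson and G.~Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, \emph{Invent. Math.} \textbf{144} (2001).

\bibitem[Ka]{Ka} D.~Kazhdan, On $\varepsilon$-representations, \emph{Israel J. Math.} \textbf{43} (1982).

\bibitem[LNP]{LNP} K.~Li, P.~W.~Nowak and S.~Pooya, Higher Kazhdan projections, $\ell_2$-Betti numbers and Baum--Connes conjectures, \emph{J. Noncommut. Geom.} \textbf{18} (2024).

\bibitem[LO]{LO} A.~Lubotzky and I.~Oppenheim, Non $p$-norm approximated groups, \emph{J. Anal. Math.} \textbf{141} (2020).

\bibitem[Vo]{Vo} D.~Voiculescu, Asymptotically commuting finite rank unitary operators without commuting approximants, \emph{Acta Sci. Math. (Szeged)} \textbf{45} (1983).

\bibitem[Wi]{Wi} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies 209, Princeton University Press, 2021.

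\end{thebibliography}

\end{document}
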